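# Thermodynamic limit of the contact density of an adsorbing lattice polymer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the self-interacting self-avoiding walk has a limiting free energy for every strength of the monomer–monomer attraction, and that it equals the free energy of polygons. This holds in the bulk in all dimensions $d\ge2$, and at an attractive substrate for $d\ge3$. On the simple-cubic lattice it follows that the microcontact entropy per monomer converges to a continuous concave function of the two contact fractions. The convex region of the microcanonical entropy therefore disappears for long chains, unless the system is exponentially wide. We also show that, in the zero-temperature limit, the adsorbed fraction is restricted to the values $1,\frac12,\frac13,\dots,0$ for almost all values of the scaled surface attraction.

*Keywords:* microcanonical analysis, adsorption, interacting self-avoiding walk, thermodynamic limit, layering

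## 1. Introduction

Whether a feature of an entropy curve signals a phase transition or a finite-size effect is decided by the entropy per particle of the infinite system. This limit is usually constructed by gluing small systems into large ones. For a self-attracting chain the method fails, because the ends may be buried where no second chain can be attached. Splitting or unfolding the chain does not help, since either can destroy a number of contacts proportional to its length.

Bachmann [1] estimated the contact density of a 250mer near a substrate and derived microcanonical entropies from it. He found steps in the ground-state entropy, caused by layering, and a convex region that is expected to vanish for long chains (see also [2,3]).

Rigorously, the limiting free energy is known to exist for adsorbing walks without self-interaction [4], for polygons with any self-interaction, and for self-repelling walks [5,6]. Its equality for self-attracting walks and polygons has been supported numerically [5,7]. Ueltschi [8] proved existence for weak attraction and steps of unbounded range. Hammond and Helmuth [9] did so for bounded steps and a weak attraction between parallel bonds. Stronger attraction has been treated for restricted paths, such as partially directed ones [10]. To our knowledge, existence for unrestricted walks at arbitrary attraction has remained open, even without a substrate.

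We settle this question and then determine the long-chain behavior of the quantities studied in [1]. As in Hammersley's theorem on polygons [11], two walks are joined into one ring. The new step is to let them overlap, and to repair the overlaps by a local rewiring that works at any density. Concatenation of bridges and mirror images, insertion of lattice planes, and merging of rings by exchanging bonds are standard devices [12,13].

## 2. Adsorption Model and Existence of the Free Energy

A conformation is a self-avoiding walk of $N$ monomers in the half-space $x_d\ge1$ of $\mathbb Z^d$, $d\ge3$. We call $x_d$ the height. Let $n_s$ be the number of monomers at height 1, and $n_m$ the number of non-bonded nearest-neighbor pairs. A walk or polygon has weight $e^{\alpha n_s+\beta n_m}$. The energy $E=-n_m-\varepsilon n_s$ of [1] corresponds to $\beta=1/T$ and $\alpha=\varepsilon/T$, with $k_B=1$.

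Conformations are counted up to horizontal translations. Let $Z_N(\alpha,\beta)$ be the total weight of the walks with $n_s\ge1$. Then $Z_N(0,\beta)$ is the usual bulk partition function. This section also covers the bulk model on $\mathbb Z^2$. There, both directions count as horizontal, and all references to heights and to the substrate are to be ignored.

Below, $c$ denotes constants depending only on $d$, and $C$ denotes constants of the form $c(1+|\alpha|+|\beta|)$. Their values may change from line to line.

A *bridge* is a walk whose first and last monomers lie at height 1 and are the only monomers with minimal and maximal $x_2$, respectively. A single monomer at height 1 is a bridge. When two bridges are joined by a bond in direction $e_2$, their values of $N$, $n_m$ and $n_s$ add. The total weight $B_N$ of bridges is thus supermultiplicative, so

$$f(\alpha,\beta):=\lim_{N\to\infty}\frac{\ln B_N}{N}=\sup_N\frac{\ln B_N}{N},\qquad |f|\le C. \tag{1}$$

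**Theorem 1.** *Let $\eta=1/(3d+1)$. For all real $\alpha,\beta$,*

$$B_N\le Z_N\le\exp\left(Nf+CN^{1-\eta}\right). \tag{2}$$

*In particular, $N^{-1}\ln Z_N\to f$. Walks grafted at one end, and polygons that touch the substrate, have the same limiting free energy.*

We first compare polygons with bridges. Let $P_n(H)$ be the total weight of the $n$-monomer polygons that stay at heights at most $H$. They need not touch the substrate.

**Lemma 1.** $P_n(H)\le H^2n^de^{nf+C}$.

*Proof.* A polygon has a bond in its plane of minimal $x_1$, and a different bond in its plane of maximal $x_1$. Mark one of each by a fixed rule. Classify polygons by the directions, heights and relative position of the marked bonds. There are at most $cH^2n^d$ classes. Let $W$ be the weight of one class.

Take $M$ polygons from this class and reflect every second one in the $x_1$ direction. Line them up so that marked bonds face each other at distance 2. Replace each facing pair by two parallel paths of two steps. This gives one polygon, a *chain*, with $M(n+2)-2$ monomers. Each junction changes the weight by a factor of at most $e^C$. The chain determines its constituents, since they occupy successive ranges of $x_1$. Their transverse displacements cancel in pairs, so we can place the chain in $|x_2|<2n$.

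Delete the unused marked bond $\{p,q\}$ at the left end, labeled so that $q-p$ is a positive unit vector. Prolong $p$ by one step $-e_1$, then straight to $x_2=-2n$, then down to height 1, and finally by one step $-e_2$. Prolong $q$ likewise towards $x_2=+2n$.

The result is a bridge. The number $a$ of added monomers depends only on the class. By (1),

$$W^Me^{-C(M+a)}\le e^{f\,[M(n+2)-2+a]}.$$

Letting $M\to\infty$ gives $W\le e^{nf+C}$. ∎

A *cell* is a box $Q$ of sites with an even number of sites along each side. Its *padding* consists of the sites of the half-space at maximum-norm distance 1, 2 or 3 from $Q$. A *port* is a lattice edge $\{p,p+e\}$ with $p\in Q$ and $p+e\notin Q$. Its *rod* is the path $p+e,\,p+2e,\,p+3e$, and its *tip* is $p+3e$. We use cells that either rest on the substrate or have room for the full padding below.

**Lemma 2 (rewiring).** *Let $S$ be a nonempty even set of ports of a cell, and let $\mathcal M$ be any pairing of $S$. The padding contains disjoint paths whose ends are exactly the tips of $S$ and which, together with $\mathcal M$, form a single cycle.*

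*Proof.* We first put the ports in order. Start at a corner $q_0$ of $Q$. Obtain the corner $q_k$ from $q_{k-1}$ by switching coordinate $k$ (mod $d$) to its other extreme value. The corners $q_0,\dots,q_{2d-1}$ are distinct, and $q_{2d}=q_0$.

Let $F_k$ be the face normal to axis $k+1$ (mod $d$) that contains $q_{k-1}$ and $q_k$. Since $F_{k+d}$ is opposite to $F_k$, each face occurs once. The face $F_k$ consists of an even number of slices normal to axis $k$. Traversing these by one serpentine, alternately forwards and backwards, gives a Hamiltonian path of $F_k$ from $q_{k-1}$ to $q_k$.

For $j=1,2,3$, move each of these paths outwards by $j$ units. If $e,e'$ are the outward normals of $F_k,F_{k+1}$, connect their paths by the two straight segments

$$q_k+je\;\to\;q_k+je+je'\;\to\;q_k+je'.$$

If $Q$ rests on the substrate, omit the bottom face and its two connections. Otherwise omit any one connection. We obtain a self-avoiding path $\Gamma_j$ at distance exactly $j$ from $Q$. The three paths $\Gamma_j$ meet all rods in the same order.

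Number the rods of $S$ as $1,\dots,2m$ in this order. Occupy them, and join rods $2i-1$ and $2i$ along $\Gamma_1$ for every $i$. Together with $\mathcal M$ this is a union of cycles.

Now take $i=1,\dots,m-1$ in turn. If rods $2i$ and $2i+1$ lie on different cycles, delete the outermost bond of each, and insert the arcs of $\Gamma_2$ and $\Gamma_3$ between them. This merges the two cycles. Different $i$ use disjoint rods and arcs. At the end all consecutive rods lie on the same cycle. ∎

**Lemma 3 (joining).** *For $N\ge c$,*

$$Z_N^2\le e^{CN^{1-\eta}}\sum_{|n-2N|\le cN^{1-\eta}}P_n(cN).$$

*Proof.* Fix the horizontal position of the first monomer. There remain at most $N(2N)^d$ choices for the first and last sites. It therefore suffices to bound the weight of the pairs $(\omega,\omega')$ of walks with given common first and last sites.

Let $\ell$ be the least even integer with $\ell\ge N^\eta$, and let $r=\lceil(N/\ell)^{2/3}\rceil$. Then

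$$N/\ell\le N^{1-\eta},\qquad r\ell^d\le cN^{1-\eta}. \tag{3}$$

*Step 1: cutting.* For $t\in\{2,4,\dots,\ell\}$, cut the lattice between $x_i=j$ and $x_i=j+1$, for all $i$ and all $j\equiv t\pmod\ell$. This divides it into cells with sides at most $\ell$. Call a monomer *marginal* if it has a neighboring site in another cell.

In each direction, a given monomer is next to a cut for at most one $t$. Hence, for some $t$, the two walks together have $X\le4dN/\ell$ marginal monomers. Each walk then meets at most $X+1$ cells.

*Step 2: shifting.* Consider the $r^2$ shifts $\tau=\ell(k_1e_1+k_2e_2)$ with $0\le k_1,k_2<r$. They preserve the cells and the weights. A cell of $\omega$ coincides with a given shifted cell of $\omega'$ for at most one $\tau$. So for some $\tau$, the walks $\omega$ and $\omega'+\tau$ share at most $(X+1)^2/r^2\le cr$ cells. Replace $\omega'$ by this translate.

Connect the cells of the two first monomers by a *corridor* of at most $2r$ successively adjacent cells. Do the same for the last monomers. Call a cell *bad* if it meets both walks or belongs to a corridor, and *good* otherwise. There are $b\le cr$ bad cells. A good cell meets at most one walk and contains no chain end.

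Following $\omega$, a corridor, $\omega'$ backwards, and the other corridor gives a closed *circuit* of cells. It visits every bad cell. It is not confined to one cell, since $N>\ell^d$.

*Step 3: opening ports.* Consider the wall between two adjacent cells.

- If at least one cell is good, the wall is crossed by no corridor and by at most one of the walks. Open the ports occupied by that walk.
- If both cells are bad, open one port if the circuit crosses the wall an odd number of times, and two ports otherwise.

On every wall, the number of open ports has the parity of the number of crossings. Every bad cell thus has an even, positive number of open ports.

Now insert six lattice planes into each cut, so that every cell acquires its own padding. The two rods of a port become collinear, with adjacent tips. At every open port, place a bond, called a *link*, between these tips.

In a good cell, keep the piece of the walk and extend it along the rods of the open ports. Empty each bad cell, and fill its padding by Lemma 2 with an arbitrary pairing. Every occupied site now has degree two, so we have a union of disjoint cycles. Each cycle visits a bad cell, because the retained pieces of the walks contain no cycle.

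*Step 4: merging.* Treat the bad cells one at a time. Erase the contents of the padding of the current cell. The remaining arcs of the cycles through it define a pairing of its open ports. Refill the padding by Lemma 2 for this pairing.

This merges all cycles through the cell and leaves the others unchanged. Links that were on a common cycle stay on a common cycle. At the end, therefore, the links of any one bad cell lie on one cycle.

Two bad cells visited successively by the circuit either share a link or are connected by a retained arc of a walk. Hence all bad cells lie on the same cycle, and we have a single polygon. Its heights are at most $cN$.

*Step 5: counting.* A non-marginal monomer of a good cell has the same bonds, neighbors and substrate contact in the polygon as in its own walk. The other monomers number at most $X+2b\ell^d$ in the two walks, and at most $7X+b(\ell+6)^d$ in the polygon. By (3), the length and the contact numbers of the polygon differ from the totals for the two walks by at most $cN^{1-\eta}$.

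To recover $(\omega,\omega')$ from the polygon, it suffices to record:

- $t$, $\tau$ and the horizontal position of the polygon;
- the positions of the bad cells;
- for each walk, its bonds with an endpoint in a bad cell.

Indeed, the polygon displays all the remaining arcs. Each is attached to a recorded bond, which identifies its walk. The number of records is at most $\exp[cr(\ell^d+\ln N)]\le\exp(cN^{1-\eta})$. Summing over pairs proves the lemma. ∎

*Proof of Theorem 1.* Lemmas 1 and 3 give the upper bound in (2); bounded $N$ is absorbed in $C$. The lower bound holds because bridges are walks. The weight of the grafted walks lies between $B_N$ and $Z_N$.

For polygons touching the substrate, Lemma 1 gives the upper bound. Conversely, Lemma 3 supplies arbitrarily large $n$ and a class as in Lemma 1 with $\ln W=nf-o(n)$. Form chains from this class.

Pushing a bond of an extreme plane outwards by one unit adds two monomers and changes the weight by a factor of at most $e^C$. Given a large even length, choose $M$ so that a number of pushes bounded independently of $M$ brings every chain down to the substrate and up to that length. The lower limit of the polygon free energy is thus at least $(\ln W-C)/(n+2)$, which tends to $f$. ∎

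The proof applies without change if $n_m$ counts pairs of parallel bonds on a common plaquette. It therefore also removes the weak-attraction hypothesis of [9, Theorem 2.1] for nearest-neighbor steps.

## 3. Microcontact Entropy of Long Chains

From now on $d=3$. As in [1], a steric wall restricts the polymer to $L$ layers, and $g_{n_mn_s}$ is the number of conformations with given contact numbers. We assume

$$L\to\infty,\qquad N^{-1}\ln L\to\lambda\in[0,\infty).$$

Widths proportional to $N$ have $\lambda=0$. Define

$$s(x,y)=\inf_{\alpha,\beta}\,[f(\alpha,\beta)-\beta x-\alpha y],\qquad D=\{x\ge0,\ 0\le y\le1,\ x+y\le2\}.$$

**Theorem 2.** *The function $s$ is concave, continuous and nonnegative on $D$, and $f=\max_D(s+\beta x+\alpha y)$. Let $N\to\infty$ with $(n_m/N,n_s/N)\to(x,y)$.*

*(a) If $n_s\ge1$, then $\limsup N^{-1}\ln g_{n_mn_s}\le s(x,y)$. For $(x,y)$ in the interior of $D$, the limit exists and equals $s(x,y)$.*

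*(b) If $n_s=0$, then $\limsup N^{-1}\ln g_{n_m0}\le s(x,0)+\lambda$. For $0<x<2$, the limit exists and equals this bound.*

*Proof.* A *row* is a maximal run of occupied sites parallel to an axis. A walk with $R$ rows has $3N-R$ adjacent occupied pairs. Exactly $n_s$ vertical rows start at height 1, so the number of other rows is

$$\Delta=2N+1-n_m-n_s\ge2. \tag{4}$$

Hence $(n_m/N,n_s/N)\in D$. The four corners of $D$ are approached by bridges that are, apart from short leads, a line at height 2, a line on the substrate, a filled square on the substrate, and a filled cube.

To each nonempty class of bridges with given $(N,n_m,n_s)$, assign the point $(n_m/N,n_s/N)$ and the value $N^{-1}\ln(\text{size of the class})$. These values lie in $[0,\ln6]$. Since $B_N$ is a sum over polynomially many classes, $f$ is the supremum of value${}+\beta x+\alpha y$ over all classes.

By Legendre duality [14, §12], $s$ is the upper semicontinuous concave envelope of these data, with domain $D$. In the interior of $D$ it is the supremum over their finite convex combinations. An upper semicontinuous concave function that is finite on a convex polygon is continuous there [14, Theorem 10.2]. This proves the first assertion.

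The upper bound in (a) follows from $g_{n_mn_s}\le Z_Ne^{-\alpha n_s-\beta n_m}$ and Theorem 1.

For the lower bound we must adjust the contact numbers exactly. An *arch* is the bridge in the $(x_2,x_3)$ plane that takes one step along the substrate, rises to height 2, runs straight, descends, and takes one more step. An arch of six monomers has $(n_m,n_s)=(1,4)$, and a longer one has $(0,4)$. Concatenating $i$ short arches, one long arch and single monomers realizes every triple $(N',n_m,n_s)=(N',i,j)$ with

$$j\ge4i+4,\qquad N'\ge2i+j+3. \tag{5}$$

For small $\delta>0$, write $(x,y)=(1-\delta)(x',y')+\delta(\frac1{10},\frac12)$, with $(x',y')$ in the interior of $D$. Choose a finite convex combination of classes with mean $(x',y')$ and mean value at least $s(x',y')-\delta$. Concatenate arbitrary bridges from these classes in the corresponding proportions, up to total length $(1-\delta)N+O(1)$.

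The missing triple is $\delta N(1,\frac1{10},\frac12)+o(N)$, which satisfies (5) for large $N$. One final bridge therefore makes all three numbers exact. The heights are bounded independently of $N$, so these walks fit below the wall. Thus

$$\liminf N^{-1}\ln g_{n_mn_s}\ge(1-\delta)\,[s(x',y')-\delta],$$

and $\delta\to0$ proves (a).

For (b), lift a bridge by one layer and add two monomers at each end, obtaining a bridge with $n_s=4$. This shows $f(\alpha,\beta)\ge f(0,\beta)$ for all $\alpha$. By monotonicity,

$$f(\alpha,\beta)=f(0,\beta)\quad\text{for }\alpha\le0, \tag{6}$$

and hence $s(x,0)=\inf_\beta[f(0,\beta)-\beta x]$. The walks with $n_s=0$ have total weight at most $LZ_N(0,\beta)$, which gives the upper bound. For the lower bound, take the bridges constructed above for a small $y>0$ and lift them by $1,\dots,L-O(1)$ layers. Then let $y\to0$. ∎

## 4. Microcanonical Entropy, Layering and Adsorption

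Let $\lambda=0$ and $\varepsilon>0$. Let $S^\varepsilon(E)$ be the logarithm of the number of conformations with energy in $[E,E+1)$. The unit window only avoids arithmetic gaps in the spectrum: it admits exactly one integer $n_m$ for each $n_s$.

Suppose $E/N\to-w$ with $0<w<\max(2,1+\varepsilon)$. The line $x+\varepsilon y=w$ then meets the interior of $D$, and Theorem 2 gives

$$\frac{S^\varepsilon(E)}{N}\to\max\{s(x,y):(x,y)\in D,\ x+\varepsilon y=w\}. \tag{7}$$

The limit is concave in $w$, and the convergence is locally uniform. Any convex region in this energy range thus has depth $o(N)$, as anticipated in [1,3].

As $w$ approaches its maximum, (7) tends to $s(2,0)$ for every $\varepsilon<1$, and to $s(1,1)$ for every $\varepsilon>1$. If $N\to\infty$ is taken first, the residual entropy therefore has no steps below $\varepsilon=1$. Layering survives instead on the edge $x+y=2$ of $D$, where a compact film of $k$ layers has $y=1/k$.

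**Theorem 3.** *The function $h(y)=s(2-y,y)$ is affine on each interval $[\frac1{k+1},\frac1k]$, $k\ge1$.*

*Proof.* Fix a real $u$ and put $\Phi=\sup_k[h(1/k)+u/k]$. By continuity, $\Phi\ge h(0)\ge0$. We show that $h(y)+uy\le\Phi$ for all $y$. Taking $-u$ to be the slope of the chord of $h$ over $[\frac1{k+1},\frac1k]$ then proves the theorem, by concavity.

By Theorem 2 and (4), it suffices to show that the walks with $n_s\ge1$ and $\Delta\le\delta N$ satisfy

$$\sum e^{un_s}\le e^{N(\Phi+\xi)} \tag{8}$$

for any $\xi>0$, once $\delta$ is small and $N$ is large.

*Fillings of boxes.* If a walk fills a box and has no end in it, its bonds meeting the box form a *filling*: a system of paths between ports. Lemma 2, with $\Gamma_1$ and $\Gamma_3$ exchanged, closes these paths into one polygon outside the box. On a face without open ports, we replace the Hamiltonian path by the straight segment between its corners. The polygon and its position determine the filling.

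For a cube of even side $m$, placed away from the substrate, this adds $O(m^2)$ monomers. The contact fractions tend to $(2,0)$ as $m\to\infty$. Lemma 1 and the definition of $s$ bound the number of fillings by $\exp(m^3[h(0)+o(1)])$.

A *film* is a filled $\ell\times\ell\times k$ box on the substrate, $\ell$ even, with an empty layer above it. If $k$ is odd, include that layer in the cell. Only lateral ports are open, so closing adds $O(\ell)$ monomers at fixed $k$. A film therefore has at most $\exp(\ell^2k[h(1/k)+o(1)])$ fillings as $\ell\to\infty$.

*Decomposition.* Let $m$ be even and $K=m^4$. Let $\ell\ge K$ be a multiple of $m$, and let $\delta=1/(K\ell^2)$. Divide the half-space into columns of cross-section $\ell\times\ell$, and these into cubes of side $m$. Let $V$ be the set of monomers that do not belong to a film of height at most $K$ at the bottom of a column.

All but $2\Delta$ columns contain neither an end of a horizontal row nor a lower end of a vertical row above height 1. Such a column is empty, or is filled exactly up to some height. Hence $V$ has at most $N/K+2\Delta\ell^2\le3N/K$ monomers at height 1.

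Removing the films creates at most $4N/\ell$ new row ends, so $V$ has at most $cN/K$ rows. A cube that meets $V$ without being contained in it contains an end of such a row. Thus all but $cm^3N/K=cN/m$ monomers lie in films or in cubes contained in $V$. Call the remaining monomers *stray*. Also count as stray the contents of the at most two films or cubes that contain a chain end.

*Counting.* Any $m$ consecutive monomers meet at most eight cubes. The walk therefore meets a connected set of at most $cN/m$ cubes. Up to horizontal translation, there are at most $e^{cN/m}$ such sets touching the substrate. Specifying the full cubes, the films, and the stray monomers with their bonds costs a further factor $\exp(cN\ln m/m)$.

Given these data, the fillings determine the walk up to orientation. The monomers of $V$ at height 1 contribute a factor of at most $e^{3|u|N/K}$. Each film, including its surface weight, and each cube contributes at most $e^{\Phi+o(1)}$ per monomer. Choosing first $m$ and then $\ell$ large proves (8). ∎

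To interpret this, set $\varepsilon=1+uT$, that is, $\alpha=\beta+u$. By Theorem 2, the contact fractions in the canonical ensemble concentrate on the maximizers of

$$s(x,y)+uy-\beta(2-x-y).$$

As $T\to0$, these approach the maximizers of $h(y)+uy$ on the edge $x+y=2$. For all but countably many $u$ that maximizer is unique, and by Theorem 3 it belongs to $\{1,\frac12,\frac13,\dots\}\cup\{0\}$. In particular, the limiting adsorbed fraction jumps from at most $\frac12$ to $1$ at

$$u=2\left[h(\tfrac12)-h(1)\right].$$

Finally, consider adsorption at fixed $\beta\ge0$. Counting walks gives $f(0,\beta)\le2\beta+\ln5$, and the compact monolayer gives $f(\alpha,\beta)\ge\alpha+\beta$. Together with (6) and convexity, this shows that $f$ is constant up to a point $\alpha_c\in[0,\beta+\ln5]$ and strictly increasing beyond it. So the adsorption transition, known for polygons and self-repelling walks [6], exists for self-attracting walks too.

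For general $\lambda$, Theorem 2 shows that the free energy per monomer between substrate and wall tends to

$$\max\{f(\alpha,\beta),\ f(0,\beta)+\lambda\}.$$

If $\lambda>0$, the two branches cross at a unique $\alpha_\lambda>\alpha_c$. By convexity, the adsorbed fraction jumps there from zero to at least $\lambda/(\alpha_\lambda-\alpha_c)$. In an exponentially wide system, the first-order character of adsorption thus persists for infinite chains.

In summary, the contact density has a thermodynamic limit, and the single function $s$ determines the long-chain thermodynamics for every $\varepsilon$ and $T$. We have not determined the order of the adsorption transition for $\lambda=0$, or which film thicknesses occur. Nor do we prove a collapse transition, or that the layering jumps remain sharp at $T>0$.
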